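# The Hawking temperature of interacting quantum fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kay and Wald proved that an invariant Hadamard state of a *linear* scalar field on a spacetime with a bifurcate Killing horizon is thermal at the Hawking temperature, on a subalgebra determined by characteristic data. We prove thermality on the whole exterior algebra for *arbitrary* local quantum fields, of any spin and with any interaction. The spacetime is real-analytic, and the Hadamard condition is replaced by the analytic microlocal spectrum condition. The proof also gives the CRT and spin–statistics theorems. We deduce that no theory with nontrivial dynamics has an invariant analytic state on rotating Kerr or on Schwarzschild–de Sitter spacetime. Finally, for ordinary smooth Hadamard states, we prove the Kay–Lupo conjecture on a Kruskal black hole in a box.

## 1. Introduction

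Does regularity at a Killing horizon force an invariant state to have the Hawking temperature $\kappa/2\pi$? The best previous answers are of three kinds.

* **Linear fields.** Kay and Wald [KW] proved uniqueness and, given a wedge reflection, the KMS property on a large subalgebra; see also [K]. They also proved non-existence on Schwarzschild–de Sitter and, using a superradiance property, on Kerr. Their argument rests on the two-sided characteristic Cauchy problem, later solved by Lupo [Lu]. Sanders [Sa] and Gérard [G] proved existence theorems.
* **General fields with maximal symmetry.** Bisognano and Wichmann [BW] treated Minkowski space, and Bros, Epstein and Moschella [BEM] treated de Sitter space. Both use a global spectral condition.
* **General fields with additional postulates.** Sewell [Se] and his successors [SV, GLRV] postulate a quantum theory on the horizon itself, with a positive-energy or modular condition for its null translations. Interacting fields in more than two dimensions are not expected to restrict to null surfaces [BCFM]. Haag, Narnhofer and Stein [HNS] find the temperature of a state already assumed to be KMS. Jacobson [Ja] gives a formal path-integral argument.

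Theorem 1 answers the question for general fields on general real-analytic spacetimes. It assumes locality, invariance, and the short-distance condition that defines *analytic states* [SVW, SW1, SW2]. It needs no field equation, horizon algebra, Euclidean section or wedge reflection. The Killing field need not be assumed timelike. Section 7 shows that the theorem becomes false if "analytic" is weakened to "smooth".

Theorem 2 extends the Kay–Wald non-existence results to interacting fields. Earlier obstructions to spacelike thermal flows [PSV, So] assume thermality, together with a lower bound on singularities or on commutators. We assume neither.

Theorem 3 proves the conjecture of Kay and Lupo [KL], who had established an analogue for a massless field in two-dimensional Minkowski space.

To my knowledge all three theorems are new. Complex boosts and the use of invariant cores come from Jost [Jo] and [BW]. Hollands [Ho] combined analytic wave front sets with Jost's argument to prove PCT for operator product expansions. The difficulty here is that the microlocal hypothesis gives no control of domains of holomorphy, which may shrink arbitrarily as the number of fields grows. We show that one small open set of configurations near a bifurcation point, for each number of fields, is enough.

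## 2. Setting and results

### Spacetime

Let $(M,g)$ be a connected, time-oriented, strongly causal, real-analytic Lorentzian manifold of dimension $d\ge2$. Let $X$ be an analytic Killing field with complete flow $\chi_t$. Put
$$\Lambda(t)(x^0,x^1,x^\perp)=(x^0\cosh t+x^1\sinh t,\ x^1\cosh t+x^0\sinh t,\ x^\perp).$$

A **bifurcation point** with surface gravity $\kappa>0$ is a zero $p$ of $X$ at which $d\chi_t=\Lambda(\kappa t)$ in some orthonormal basis $e_0,\dots,e_{d-1}$, with $e_0$ future-directed. Every point of the bifurcation surface of a bifurcate Killing horizon is one. On a small ball $N$ in the corresponding normal coordinates, define
$$j=\Lambda(i\pi):(x^0,x^1,x^\perp)\mapsto(-x^0,-x^1,x^\perp).$$

Two open sets are *causally disjoint* if no causal curve joins them. A **right wedge at $p$** is a nonempty $\chi$-invariant open set $W$ that is causally disjoint from some open set $L$ containing $\exp_p(-se_1)$ for all small $s>0$. The right exterior of a two-sided black hole is an example, with $L$ the left exterior.

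### Fields

We consider finitely many Hermitian fields $\Phi^i$, each a tensor or spinor field, and each declared to be Bose or Fermi. Complex fields are split into real and imaginary parts. We usually suppress the label $i$. Let $\mathcal P(O)$ be the unital algebra generated by the $\Phi(f)$ with test section $f$ supported in $O$.

Let $C^+$ be the set of nonzero covectors that are nonnegative on future-directed vectors, and let $C^-=-C^+$. Fourier transforms use the kernel $e^{-ix\cdot\xi}$. Define
$$Z_n=\{(x_1,\xi_1;\dots;x_n,\xi_n)\in T^*M^n\setminus0:\ \text{the last nonzero }\xi_l\text{ lies in }C^+\}.$$
Our hypotheses are as follows.

* **(W)** The $\Phi(f)$ depend linearly on $f$ and act on a dense domain $\mathcal P(M)\Omega$ in a Hilbert space $\mathcal H$, with $\|\Omega\|=1$ and $\Phi(\bar f)\subset\Phi(f)^*$. Writing $\omega(A)=\langle\Omega,A\Omega\rangle$, the functions $w_n=\omega(\Phi(x_1)\cdots\Phi(x_n))$ are distributions.
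* **(L)** Fields smeared in causally disjoint open sets anticommute if both are Fermi, and commute otherwise.
* **(I)** There is a self-adjoint $K$ with $K\Omega=0$ and $\alpha_t(\Phi(f)):=e^{itK}\Phi(f)e^{-itK}=\Phi(\chi_{t*}f)$.
* **(A)** The analytic wave front sets satisfy $WF_A(w_n)\subset Z_n$ for all $n$.

Condition (A) is the definition of an analytic state in [SW2, §4.1], and is weaker than the condition of [SVW]. It holds for the vacuum of every Wightman theory, by (F3) below. It survives analytic conformal rescaling, so two-dimensional conformal field theories give interacting examples on two-dimensional black holes. Analytic states of free fields on general analytic spacetimes are constructed in [GW].

**Theorem 1.** *Assume (W), (L), (I), (A), and let $p$ be a bifurcation point with surface gravity $\kappa$.*

1. *(Spin and statistics.) Every Fermi tensor field and every Bose spinor field vanishes.*
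2. *(CRT.) There is an antiunitary involution $J$ that fixes $\Omega$, commutes with $e^{itK}$ and implements $j$. For scalar fields smeared in $N$,*
$$J\,\Phi(f_1)\cdots\Phi(f_n)\Omega=\Phi(\bar f_1\circ j)\cdots\Phi(\bar f_n\circ j)\Omega .$$
*The formula for general spin is (7) below.*
3. *(Hawking temperature.) For every right wedge $W$ at $p$ and every $A\in\mathcal P(W)$, the vector $A\Omega$ lies in the domain of $e^{-\pi K/\kappa}$, and*
$$e^{-\pi K/\kappa}A\Omega=JA^*\Omega.\tag{1}$$
*The state $\omega$ is KMS on $\mathcal P(W)$ for $\alpha_t$ at inverse temperature $2\pi/\kappa$.*
4. *(Modular theory.) Suppose all fields are Bose, and let $L$ be as above. Let $\mathcal M$ be an $\alpha_t$-invariant von Neumann algebra with cyclic vector $\Omega$. Assume it commutes with $\mathcal P(L)$ in the weak sense that $\langle B\Omega,Y\Omega\rangle=\langle Y^*\Omega,B^*\Omega\rangle$ for $Y\in\mathcal M$, $B\in\mathcal P(L)$. Then $\Omega$ is separating, the modular operator is $e^{-2\pi K/\kappa}$, and the modular conjugation is $J$.*

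Two analytic states that agree on $W$ agree everywhere, by Lemma 5(a) below. Theorem 1 therefore also gives uniqueness: *if a theory has at most one KMS state on $W$ at the Hawking temperature, it has at most one invariant analytic state.*

**Theorem 2.** *Assume (W), (L), (I), (A) and $K\ne0$. Let $W$ be a right wedge at $p$.*

1. *If $W$ is also a right wedge at a bifurcation point $p'$, then $\kappa'=\kappa$.*
2. *If $d\ge3$, then $X$ is nowhere spacelike in $W$.*

The condition $K\neq0$ says only that some field is not constant along the Killing orbits. In nondegenerate Schwarzschild–de Sitter spacetime, the static region is a right wedge for two horizons with different surface gravities. In subextremal Kerr or Kerr–Newman spacetime with $a\ne0$, the horizon Killing field is spacelike far out in the equatorial plane. So on these spacetimes, extended across their bifurcate horizons, no theory with nontrivial dynamics has an invariant analytic state.

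**Theorem 3.** *Consider the Klein–Gordon field of mass $m\ge0$ on the part of Kruskal spacetime to the left of a wall $r=R$ in the right exterior, with Dirichlet conditions on the wall. It has no state that is invariant under the Schwarzschild Killing flow and Hadamard in the interior.*

Theorem 3 makes no analyticity assumption on the state.

## 3. Microlocal preliminaries

We use three facts from [H, Theorems 8.5.6′ and 8.4.15, Lemma 8.4.17].

* **(F1)** Let $\varphi$ be real and $C^2$. If $\varphi|_{\operatorname{supp}u}$ has a local maximum at $x$ and $d\varphi(x)\ne0$, then both covectors $(x,\pm d\varphi(x))$ lie in $WF_A(u)$.
* **(F2)** Let $\Gamma,\Gamma'$ be open convex cones with $\overline{\Gamma'}\subset\Gamma\cup\{0\}$. Suppose all covectors of $WF_A(u)$ near $x_0$ lie in the dual cone of $\Gamma$. Then near $x_0$, $u$ is the boundary value of a function $F(x+iy)$ that is holomorphic for $x$ near $x_0$ and small $y\in\Gamma'$, with $|F|\le C|y|^{-\nu}$ for some $C,\nu$.
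* **(F3)** If $u$ is tempered and $\hat u$ is supported in a closed cone, then all covectors of $WF_A(u)$ lie in that cone.

By (W), $\Psi_n=\Phi(x_1)\cdots\Phi(x_n)\Omega$ is an $\mathcal H$-valued distribution. For $\psi\in\mathcal H$ put $u^n_\psi=\langle\psi,\Psi_n\rangle$; inner products are linear in the second argument. The next two lemmas are known [SVW, SW2].

**Lemma 4.** $WF_A(u^n_\psi)\subset Z_n$ *for every $\psi$.*

*Proof.* A covector lies outside $WF_A$ exactly when the FBI transform is uniformly exponentially small near it. The squared norm of the FBI transform of $\Psi_n$ at $(x,\xi)$ is the FBI transform of $w_{2n}$ at
$$(x_n,-\xi_n;\dots;x_1,-\xi_1;x_1,\xi_1;\dots;x_n,\xi_n).$$
If $\xi\neq0$ and $(x,\xi)\notin Z_n$, this point is not in $Z_{2n}$. Apply (A) and the Cauchy–Schwarz inequality. ∎

**Lemma 5.**

(a) *A distribution on a connected open subset of $M^n$ with $WF_A\subset Z_n$ is zero if it vanishes on a nonempty open set.*

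(b) *For each $n\geq1$ choose nonempty open sets $O^n_1,\dots,O^n_n$. Then $\Omega$ and the vectors $\Phi(f_1)\cdots\Phi(f_n)\Omega$ with $\operatorname{supp}f_l\subset O^n_l$ span a dense subspace.*

(c) *Suppose $\Phi^i(f)\Omega=0$ and $f$ is supported in an open set causally disjoint from a nonempty open set $O'$. Then $\Phi^i(f)=0$.*

*Proof.* (a) Otherwise some coordinate ball in the complement of the support touches the support. Then (F1) contradicts $Z_n\cap(-Z_n)=\emptyset$.

(b) If $\psi$ is orthogonal to these vectors, then every $u^n_\psi$ vanishes by (a) and Lemma 4. Hence $\psi=0$.

(c) By (L), $\Phi^i(f)$ annihilates $\mathcal P(O')\Omega$, which is dense by (b). Taking adjoints gives $\Phi^i(\bar f)=0$, and then $\Phi^i(f)=0$. ∎

We also need a standard fact about cores.

**Lemma 6.** *Let $c\in\mathbb R$. A dense $e^{itK}$-invariant subspace $\mathcal D$ of the domain of $e^{cK}$ is a core for $e^{cK}$.*

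*Proof.* Let $\psi$ be orthogonal to $\mathcal D$ in the graph inner product, let $\phi\in\mathcal D$, and let $E$ be the spectral measure of $K$. The finite measure $(1+e^{2ck})\langle\psi,E(dk)\phi\rangle$ has zero Fourier transform, so it vanishes. Thus $\langle\psi,\phi\rangle=0$ for all $\phi\in\mathcal D$, and $\psi=0$. ∎

## 4. Proof of Theorem 1

Rescale $X$ so that $\kappa=1$.

### 4.1 Geometry near $p$

Isometries commute with the exponential map, so $\chi_t=\Lambda(t)$ in normal coordinates. Each homogeneous term in the Taylor series of $g$ at $p$ is invariant under $\Lambda(t)$ for real $t$, hence for complex $t$. By analyticity, $j$ is an isometry of $N$. It exchanges $C^+$ and $C^-$.

In the fibres at $p$, choose real bases of eigenvectors of the boost generator. The eigenvalues $s_a$ are integers for tensors and lie in $\mathbb Z+\frac12$ for spinors. Extend these bases by radial parallel transport to analytic frames on $N$. The corresponding Hermitian field components satisfy
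$$\alpha_t(\Phi_a(f))=e^{s_at}\,\Phi_a(f\circ\Lambda(-t))\tag{2}$$
whenever both test functions are supported in $N$. For $a=(a_1,\dots,a_n)$, write $u_{\psi,a}$ for the corresponding component of $u^n_\psi$.

### 4.2 A tube common to all matrix elements

For integers $0<\lambda_1<\dots<\lambda_n$, put $y_\lambda=(\lambda_1e_0,\dots,\lambda_ne_0)\in\mathbb R^{nd}$. For a large integer $k$, let $\Gamma_{\lambda,k}$ be the open convex cone of vectors making an angle less than $1/k$ with $y_\lambda$. Set
$$T_{\lambda,k}=\{x+iy:\ |x|<1/k,\ |y|<1/k,\ y\in\Gamma_{\lambda,k}\}.$$

**Lemma 7.** *For each $n$ there are $\lambda$ and $k$ with the following property. For every $\psi$ and $a$ there is a holomorphic $F$ on $T_{\lambda,k}$ such that $|F(x+iy)|\le C_\psi|y|^{-k}$ and $F(\cdot+i\varepsilon y_\lambda)\to u_{\psi,a}$ as distributions on $\{|x|<1/k\}$ when $\varepsilon\downarrow0$.*

*Proof.* Let $E_{\lambda,k}$ be the set of $\psi$ for which this holds for all $a$ with $C_\psi=k$. It is convex and symmetric about $0$.

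*The sets $E_{\lambda,k}$ cover $\mathcal H$.* Fix $\psi$. Let $S$ be the compact set of unit covectors in $\bigcup_aWF_A(u_{\psi,a})$ over the origin. Put $S_m=\{\xi\in S:\xi_l=0\text{ for }l>m\}$. We choose the $\lambda_m$ inductively so that
$$\ell_m(\xi):=\sum_{l\le m}\lambda_l\,\xi_l(e_0)>0\quad\text{on }S_m .$$
Start with $\ell_0=0$ and $S_0=\emptyset$. By Lemma 4, $\xi_m(e_0)\ge0$ on $S_m$, with equality only on $S_{m-1}$. The compact set $S_m\cap\{\ell_{m-1}\le0\}$ misses $S_{m-1}$, so $\xi_m(e_0)$ has a positive lower bound on it. Any sufficiently large $\lambda_m$ therefore works.

Thus $\xi\cdot y_\lambda>0$ on $S$. Since $WF_A$ is closed, its covectors near the origin lie in the dual cone of $\Gamma_{\lambda,k}$ for large $k$. By (F2), $\psi\in E_{\lambda,k}$ after a further increase of $k$.

*Each $E_{\lambda,k}$ is closed.* Let $F$ be holomorphic on $T_{\lambda,k}$ with $|F|\le k|y|^{-k}$. For a test function $f$, put $h(\varepsilon)=\int F(x+i\varepsilon y_\lambda)f(x)\,dx$. Moving derivatives onto $f$ gives $|h^{(m)}(\varepsilon)|\le C_{m,f}\,\varepsilon^{-k}$, uniformly in $F$. By Taylor's formula, for a fixed small $\varepsilon_0$,
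$$h(0+)=\sum_{m=0}^k\frac{(-\varepsilon_0)^m}{m!}h^{(m)}(\varepsilon_0)+\frac{(-1)^{k+1}}{k!}\int_0^{\varepsilon_0}\varepsilon^kh^{(k+1)}(\varepsilon)\,d\varepsilon .$$
By dominated convergence, the boundary value is continuous under locally uniform convergence of such functions $F$. Closedness now follows from Montel's theorem.

There are countably many $E_{\lambda,k}$, so by Baire's theorem one of them has an interior point. Being convex and symmetric, it contains a ball about $0$. Scaling $\psi$ finishes the proof. ∎

### 4.3 An imaginary boost through $\pi$

A *monomial in $N$* is a word $A=\Phi_{a_1}(f_1)\cdots\Phi_{a_n}(f_n)$ with $f_l\in C_c^\infty(N)$. Write $s(A)=\sum_l s_{a_l}$. Fix any open set $L$ containing $-se_1$ for all small $s>0$.

**Proposition 8.** *For each $n$ there are open balls $O_1,\dots,O_n\subset N$ with $jO_l\subset L$, such that the $2n$ balls $O_l,jO_l$ are pairwise causally disjoint and the following holds. If $\operatorname{supp}f_l\subset O_l$ for all $l$, then $A\Omega$ lies in the domain of $e^{-\pi K}$, and*
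$$e^{-\pi K}A\Omega=e^{i\pi s(A)}\,\Phi_{a_1}(f_1\circ j)\cdots\Phi_{a_n}(f_n\circ j)\Omega.\tag{3}$$

*Proof.* Take $\lambda,k$ from Lemma 7. Let $O_l$ be the ball of radius $\delta\eta$ about $\delta\lambda_le_1$, where we choose first $\delta$ and then $\eta$ small. Then $jO_l\subset L$. By strong causality, points sufficiently near $p$ with $|x^0-x'^0|<\frac12|\vec x-\vec x'|$ are not causally related. This gives the causal disjointness.

Let $Q$ be the rectangle of $\zeta=t+i\theta$ with $|t|\le\eta$ and $0\le\theta\le\pi$. For $x_l\in O_l$,
$$\operatorname{Im}\Lambda(\zeta)x_l=\sin\theta\;\Lambda(t)(x_l^1,x_l^0,0)=\delta\sin\theta\,\big(\lambda_le_0+O(\eta)\big),\qquad \operatorname{Re}\Lambda(\zeta)x_l=O(\delta).$$
Let $\Lambda$ act diagonally on $x=(x_1,\dots,x_n)$. For all small $\varepsilon>0$, the point $\Lambda(\zeta)x+i\varepsilon y_\lambda$ lies in $T_{\lambda,k}$, and its imaginary part has norm at least $c\sin\theta$ with $c>0$ fixed. For $0<\theta<\pi$ this is also true at $\varepsilon=0$.

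Given $\psi$, take $F$ from Lemma 7, put $f=f_1\otimes\dots\otimes f_n$, and define
$$G_\varepsilon(\zeta)=\int F(\Lambda(\zeta)x+i\varepsilon y_\lambda)\,f(x)\,dx .$$
This function is holomorphic near $Q$. As $\varepsilon\downarrow0$, a change of variables gives
$$G_\varepsilon(t)\to u_{\psi,a}(f\circ\Lambda(-t)),\qquad G_\varepsilon(t+i\pi)\to u_{\psi,a}(f\circ\Lambda(-t)\circ j).$$
Both limits are uniform in $|t|\le\eta$, because distributional convergence is uniform on compact sets of test functions. On the open vertical edges, $G_\varepsilon$ converges locally uniformly and $|G_\varepsilon|\le C(\sin\theta)^{-k}$.

Let $\Pi$ be the monic polynomial with a zero of order $k+1$ at each corner of $Q$ and no other zeros. Then $\Pi G_\varepsilon$ converges uniformly on $\partial Q$, hence on $Q$ by the maximum principle. So $G=\lim G_\varepsilon$ is holomorphic inside $Q$ and continuous on $Q$ away from the corners.

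Now let $\psi$ have bounded spectral support for $K$. By (2), the entire function $\zeta\mapsto\langle e^{-i\bar\zeta K}\psi,A\Omega\rangle$ agrees with $e^{s(A)\zeta}G(\zeta)$ on $(-\eta,\eta)$. By the reflection principle they agree inside $Q$, and so at $\zeta=i\pi$:
$$\langle e^{-\pi K}\psi,A\Omega\rangle=e^{i\pi s(A)}u_{\psi,a}(f\circ j).$$
Such vectors $\psi$ form a core for the self-adjoint operator $e^{-\pi K}$. This proves (3). ∎

We call the monomials of Proposition 8 *special*, and count $1$ among them.

### 4.4 Spin and statistics

Take $n=1$ and a real $f\in C_c^\infty(O_1)$. Put $\phi=\Phi_a(f)\Omega$ and $z=\omega(\Phi_a(f)\Phi_a(f\circ j))$. Locality gives $\bar z=\sigma z$, where $\sigma=1$ for a Bose field and $\sigma=-1$ for a Fermi field. By (3),
$$e^{i\pi s_a}z=\langle\phi,e^{-\pi K}\phi\rangle,$$
which is strictly positive if $\phi\ne0$. In that case complex conjugation gives $\sigma=e^{2\pi is_a}$.

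So a field with the wrong statistics annihilates $\Omega$ when smeared in $O_1$. By Lemma 5(a) it does so wherever it is smeared. By strong causality and Lemma 5(c), it vanishes on all test sections of small support. A partition of unity shows that it is zero. This proves part 1, and we discard such fields.

### 4.5 The CRT operator

Let $m_A$ be the number of Fermi factors in a monomial $A$, so that $e^{2\pi is(A)}=(-1)^{m_A}$. On the free algebra of formal monomials in $N$, define a linear map by
$$\rho(A)=e^{i\pi s(A)}(-1)^{m_A(m_A-1)/2}\,\Phi_{a_n}(f_n\circ j)\cdots\Phi_{a_1}(f_1\circ j).$$
Direct calculation gives
$$\rho(AB)=(-1)^{m_Am_B}\rho(B)\rho(A),\qquad\rho(A)^*=(-1)^{m_A}\rho(A^*),\qquad\rho^2(A)=(-1)^{m_A}A.\tag{4}$$
Using (L) to reverse the factors in (3), we obtain
$$e^{-\pi K}A\Omega=\rho(A)\Omega\qquad\text{for special }A.\tag{5}$$

We claim that
$$\omega(\rho(A))=\omega(A)\qquad\text{for all monomials }A\text{ in }N.\tag{6}$$
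Fix $a$, and regard both sides as distributions on $N^n$. The right side is $u_{\Omega,a}$. By Hermiticity, the left side is a constant times the complex conjugate of $j^*u_{\Omega,a}$. Both $j^*$ and complex conjugation exchange $C^+$ and $C^-$, so both sides have $WF_A\subset Z_n$. Pairing (5) with $\Omega$ shows that they agree on $O_1\times\dots\times O_n$. Lemma 5(a) proves (6).

Applying (6) twice gives $\omega(A)=(-1)^{m_A}\omega(A)$. So correlation functions with an odd number of Fermi fields vanish on $N^n$, and by Lemma 5(a) on $M^n$.

For monomials $A,B$ in $N$, equations (4) and (6) give
$$\langle\rho(A^*)\Omega,\rho(B^*)\Omega\rangle=(-1)^{m_A}\omega(\rho(A)\rho(B^*))=(-1)^{m_A(1+m_B)}\omega(B^*A)=\langle B\Omega,A\Omega\rangle .$$
The last step holds because $\omega(B^*A)=0$ unless $m_A\equiv m_B \pmod 2$. Since $\mathcal P(N)\Omega$ is dense, the formula
$$JA\Omega=\rho(A^*)\Omega\tag{7}$$
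defines an antilinear isometry of $\mathcal H$. By (4), $J^2=1$.

For monomials supported in a fixed smaller ball and for small $t$, (2) shows that $\rho$ commutes with $\alpha_t$. By density, $J$ commutes with $e^{itK}$ for small $t$, hence for all $t$. In particular $JKJ=-K$. This proves part 2.

### 4.6 From special monomials to the whole wedge

Let $W$ be a right wedge, and use its set $L$ in Proposition 8. Let $\mathcal B\subset\mathcal P(L)$ be the image under $\rho$ of the set of special monomials. By (4), (5) and (7),
$$e^{\pi K}B\Omega=(-1)^{m_B}JB^*\Omega\qquad(B\in\mathcal B).$$
The space $\mathcal D=\operatorname{span}\{e^{itK}B\Omega:t\in\mathbb R,\ B\in\mathcal B\}$ is dense by Lemma 5(b). By Lemma 6 it is a core for $e^{\pi K}$.

Let $A$ be any product of fields smeared in $W$, and let $B\in\mathcal B$. Antiunitarity of $J$, locality, and the vanishing of odd correlation functions give
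$$\langle e^{\pi K}B\Omega,JA^*\Omega\rangle=(-1)^{m_B}\omega(AB^*)=(-1)^{m_B(1+m_A)}\omega(B^*A)=\langle B\Omega,A\Omega\rangle.\tag{8}$$
Apply this to $\alpha_{-t}(A)$ and use that $J$ commutes with $e^{itK}$. We find
$$\langle e^{\pi K}\phi,JA^*\Omega\rangle=\langle\phi,A\Omega\rangle\qquad\text{for all }\phi\in\mathcal D.$$
Since $\mathcal D$ is a core, $JA^*\Omega$ lies in the domain of $e^{\pi K}$ and is mapped to $A\Omega$. This is (1).

For $A,B\in\mathcal P(W)$, the function
$$H(\zeta)=\langle e^{-i\bar\zeta K/2}A^*\Omega,\ e^{i\zeta K/2}B\Omega\rangle$$
is therefore bounded and continuous on $0\le\operatorname{Im}\zeta\le2\pi$ and holomorphic inside. Its boundary values are $H(t)=\omega(A\alpha_t(B))$ and
$$H(t+2\pi i)=\langle JA\Omega,J\alpha_t(B)^*\Omega\rangle=\omega(\alpha_t(B)A).$$
This is the KMS condition, and part 3 is proved.

Under the hypotheses of part 4, the two ends of (8) remain equal when $A$ is replaced by $Y\in\mathcal M$. The same argument gives $Je^{-\pi K}Y\Omega=Y^*\Omega$. If $Y\Omega=0$, applying this to $Y_1Y$ gives $Y^*Y_1^*\Omega=0$ for all $Y_1\in\mathcal M$, so $Y=0$. By Lemma 6, $\mathcal M\Omega$ is a core for $e^{-\pi K}$. Hence the closed Tomita operator is $Je^{-\pi K}$, and part 4 follows from uniqueness of the polar decomposition. ∎

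**Remark.** For Bose tensor fields, the proof of parts 2–4 uses analyticity outside $N$ only to show that $\mathcal P(N)\Omega$ is dense. These conclusions therefore also hold on a smooth spacetime, provided the metric and state are analytic near $p$ and $\mathcal P(N)\Omega$ is dense.

## 5. Proof of Theorem 2

**Part 1.** For $A\in\mathcal P(W)$, (1) gives
$$\|e^{-\pi K/\kappa}A\Omega\|=\|A^*\Omega\|=\|e^{-\pi K/\kappa'}A\Omega\|.$$
By Lemmas 5(b) and 6, $\mathcal P(W)\Omega$ is a core for both positive operators. They define the same closed quadratic form, so they are equal. As $K\ne0$, we get $\kappa=\kappa'$.

**Part 2.** Set $\kappa=1$, and suppose $X$ is spacelike at $q\in W$. We show that $K=0$. Fix one of the fields, and write $u_\psi=\langle\psi,\Phi(\cdot)\Omega\rangle$.

*Step 1: near $q$, every $\xi\in WF_A(u_\psi)$ satisfies $\xi(X)\ge0$.*

Split $\psi=\psi_++\psi_-$ into its spectral parts for $K\ge0$ and $K<0$. By (1), on $W$ the distribution $u_{\psi_-}$ is the complex conjugate of $u_{\psi'}$, where $\psi'=Je^{\pi K}\psi_-$. Its analytic wave front set there lies in $C^+\cap C^-=\emptyset$.

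For $\psi_+$, take an analytic hypersurface through $q$ transverse to $X$, with coordinates $z$. Pull $u_{\psi_+}$ back by the local diffeomorphism $(t,z)\mapsto\chi_t(z)$, $t\in\mathbb R$, using a flow-invariant analytic frame. After a cutoff in $z$, the result is tempered, because $e^{itK}$ is unitary. By the spectral theorem, its Fourier transform is supported where the variable dual to $t$ is nonnegative. Now apply (F3).

Let $T$ be a future-directed timelike vector field, and choose $\varepsilon>0$ so small that $v=X+\varepsilon T$ is spacelike near $q$. Step 1 and Lemma 4 give, in a neighbourhood of $q$ independent of $\psi$,
$$\xi(v)>0\quad\text{for all }\xi\in WF_A(u_\psi).\tag{9}$$

*Step 2: the expected (anti)commutator vanishes near $q$.*

Since $v$ is spacelike, some timelike covector at $q$ annihilates it. So there are smooth coordinates $(y_0,y_1,y_2,\dots)$ centred at $q$ with $v=\partial/\partial y_1$ and $dy_0$ timelike. The coordinate $y_2$ exists because $d\ge3$. By strong causality, on a small closed ball $\{|y|\le r\}$, causally related points satisfy $|y-\tilde y|\le C|y_0-\tilde y_0|$.

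Let $f$ be real and supported in $\{|y|<\delta\}$. Put $\phi=\Phi(f)\Omega$ and
$$c(h)=\omega(\Phi(f)\Phi(h))\mp\omega(\Phi(h)\Phi(f)),$$
with the upper sign for a Bose field. Then $c=u_\phi\mp\overline{u_\phi}$. By (9), no covector in $WF_A(c)$ over the ball annihilates $v$. By locality, within the ball,
$$\operatorname{supp}c\subset\{|y|\le C|y_0|+(C+1)\delta\}.$$

Let $\varphi=y_2-by_0^2$ with $b=12C^2/r$. Choose $\delta$ so small that $(C+1)\delta<r/2$ and $\delta+b\delta^2<r$. On $\operatorname{supp}c\cap\{|y|=r\}$ we have $|y_0|\ge r/(2C)$, hence $\varphi\le-2r$. On $\{|y|<\delta\}$ we have $\varphi>-r$.

If $\operatorname{supp}c$ met $\{|y|<\delta\}$, then $\varphi|_{\operatorname{supp}c}$ would have a local maximum inside the ball. Since $d\varphi\ne0$ and $d\varphi(v)=0$, this contradicts (F1). Hence $c=0$ on $\{|y|<\delta\}$.

*Step 3: the dynamics is trivial.*

For a Fermi field, $c(f)=0$ gives $\phi=0$. For a Bose field, let $\mu$ be the spectral measure of $K$ in $\phi$. The vector $\phi$ lies in the domain of $K$, because $t\mapsto\chi_{t*}f$ is smooth. Differentiating $c(\chi_{t*}f)=0$ at $t=0$ gives $\int k\,d\mu(k)=0$. On the other hand, $e^{-\pi K}\phi=J\phi$ and $JKJ=-K$ give
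$$d\mu(-k)=e^{-2\pi k}\,d\mu(k).\tag{10}$$
Therefore $\int_{k>0}k(1-e^{-2\pi k})\,d\mu(k)=0$, and by (10) $\mu$ is concentrated at $0$.

In both cases, $(e^{itK}-1)\Phi(f)\Omega=0$ for all $t$ and all $f$ supported near $q$. By Lemmas 4 and 5(a), this holds for every $f$. For $f$ supported in $W$, Lemma 5(c) then gives $\Phi(\chi_{t*}f-f)=0$. This applies to each field, so $e^{itK}$ fixes the dense subspace $\mathcal P(W)\Omega$. Hence $K=0$. ∎

## 6. Proof of Theorem 3

### 6.1 What is used about the state

Let $r_0<R$ be the horizon radius. Use Kruskal coordinates with $\partial_U,\partial_V$ future-directed and
$$z:=UV=(1-r/r_0)e^{r/r_0}.$$
The flow is $(U,V)\mapsto(e^{-t}U,e^tV)$, and $j(U,V)=(-U,-V)$ is an isometry of Kruskal spacetime. The box spacetime $M_R$ is obtained by removing $\{U<0<V,\ r\ge R\}$. Let $P=\Box+m^2$.

Suppose a state as in Theorem 3 exists. Its two-point function $w$ is a positive, invariant distribution on $M_R\times M_R$ with the following properties.

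* **(K1)** $w(\cdot,Pv)=0$ whenever $v$ is smooth and compactly supported up to the wall, vanishes on the wall, and $Pv\in C_c^\infty(M_R)$. Indeed, $v$ is both the retarded and the advanced Dirichlet solution with source $Pv$, so the Dirichlet propagator annihilates $Pv$.
* **(K2)** In the left exterior, $w(f,h)-w(h,f)=iE(f,h)$, where $E$ is the usual causal propagator of that region. This holds because no causal curve joins that region to the wall.
* **(K3)** Each point has a neighbourhood $O$ such that $WF(w)\subset C^-\times C^+$ over $O\times O$. This follows from the interior Hadamard condition [R].

We show that these properties are inconsistent. No Hadamard condition at the wall, such as that of [CS], is needed.

Positivity gives a distribution $u$ with values in a Hilbert space, such that $\langle u(f),u(h)\rangle=w(\bar f,h)$. The flow is implemented by a unitary group $e^{itK}$. As in Lemma 4, (K3) gives $WF(u)\subset C^+$, where the smooth wave front set is defined by decay in norm.

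Let $\phi(U,V)=r\int_{S^2}u$. The field equation reduces to
$$(\partial_U\partial_V+q(z))\phi=0,$$
with $q$ real-analytic on $z<1$. Also $WF(\phi)\subset\{\xi_U\ge0,\ \xi_V\ge0\}$.

### 6.2 A reflection identity

**Lemma 9.** *Let $K$ be bounded and self-adjoint. Let $\gamma$ be a Hilbert-space-valued distribution near $0\in\mathbb R$ with*
$$z\gamma''+(1-iK)\gamma'+q\gamma=0,\qquad WF(\gamma)\subset\{\xi<0\}.$$
*Then the analytic continuation of $\gamma|_{z>0}$ through the lower half-plane is $\gamma|_{z<0}$.*

*Proof.* Write $q=\sum q_nz^n$. Define $F(z)=\sum c_nz^n$ by $c_0=1$ and
$$(n+1)(n+1-iK)\,c_{n+1}=-\sum_{l\le n}q_{n-l}\,c_l.$$
Since $\|(n+1-iK)^{-1}\|\le1/(n+1)$, the series converges in norm near $0$. It gives an invertible operator solution of the equation, whose values are functions of $K$.

Put $y=F^2(F^{-1}\gamma)'$. Then $zy'+(1-iK)y=0$ and $WF(y)\subset\{\xi<0\}$. For $\pm z>0$ we have $y=|z|^{iK-1}b_\pm$ with constant vectors $b_\pm$, so $y$ extends to a tempered solution on $\mathbb R$. Its Fourier transform satisfies $\xi\hat y'=-iK\hat y$. Hence $\|\hat y(\xi)\|$ is constant for $\xi>0$.

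But $\hat y(\xi)\to0$ as $\xi\to+\infty$. For the part of $y$ near $0$ this follows from the wave front condition, and for the rest from integration by parts. So $\hat y$ is supported in $\xi\le0$.

Thus $y$ is the boundary value of a holomorphic function of polynomial growth in $1/|\operatorname{Im}z|$ on the lower half-plane. Locally, this property is preserved by multiplication by $F^{\pm1}$ and by taking primitives. So it holds for $\gamma$. Finally, $\gamma$ is real-analytic for $z\ne0$ by the differential equation. ∎

Project $\phi$ onto a bounded spectral subspace of $K$. By covariance, the projected distribution has the form
$$\phi=|U|^{-iK}\gamma(z)\ \text{ on }U<0,\qquad\phi=|V|^{iK}\tilde\gamma(z)\ \text{ on }V<0.$$
Here $\gamma$ solves the equation of Lemma 9, and $\tilde\gamma$ solves it with $K$ replaced by $-K$. At $z=0$ we have $dz=U\,dV$ in the first region and $dz=V\,dU$ in the second. Both coefficients are negative, so $\gamma$ and $\tilde\gamma$ have wave front set in $\{\xi<0\}$.

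On the overlap $U,V<0$ we have $\gamma=z^{iK}\tilde\gamma$ with $z>0$. Lemma 9 continues this to $\gamma=e^{\pi K}|z|^{iK}\tilde\gamma$ for small $z<0$. By analyticity the identity holds up to the wall. Thus, on every bounded spectral subspace,
$$\phi(-U,-V)=e^{-\pi K}\phi(U,V)\qquad(U<0<V,\ r<R).\tag{11}$$

### 6.3 The contradiction

In the right exterior, use Schwarzschild time $\tau$ and the tortoise coordinate $x$, with the wall at $x=x_R$. For a function $v(\tau,x)$,
$$P(v/r)=(r-r_0)^{-1}Dv,\qquad D=\partial_\tau^2-\partial_x^2+\mathcal V(x),$$
with $\mathcal V$ smooth. The operator $D$ is also hyperbolic with $x$ as the evolution variable.

Take a real $h\in C_c^\infty(\mathbb R)$ with $h\neq0$. Let $v_0$ and $s$ be the smooth solutions of $Dv_0=Ds=0$ with data
$$(v_0,\partial_xv_0)=(0,h),\qquad(s,\partial_xs)=(h,0)\qquad\text{at }x=x_R.$$
On $x\le x_R$ put $v=b(x)v_0$, where $b$ is a real smooth cutoff equal to $1$ near $x_R$ and to $0$ for $x<x_R-1$. By finite propagation speed, $v$ has compact support. The function $f=P(v/r)$ vanishes near the wall, and we extend it by zero to the full right exterior.

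By (K1), $u(f)=0$. Since $f$ is spherically symmetric, (11) shows that every bounded spectral projection of $u(f\circ j)$ vanishes. So $u(f\circ j)=0$, and (K2) gives $E(f\circ j)=0$ in the left exterior.

On a globally hyperbolic spacetime, the kernel of $E$ on test functions is $PC_c^\infty$ [BGP, Theorem 3.4.7]. Reflecting back, $f=Pv_1$ with $v_1$ compactly supported in the full right exterior. Hence $f$ integrates to zero against the solution $s/r$. But Green's formula gives
$$\frac1{4\pi}\int f\,\frac sr\,d\mathrm{vol}=\int_{x<x_R}s\,Dv\,d\tau\,dx=-\int h(\tau)^2\,d\tau\ne0 .$$
This contradiction proves Theorem 3. ∎

## 7. Smoothness does not suffice in Theorem 1

Let $\Phi_0$ be a massive free scalar field in the Minkowski vacuum $\Omega_0$. On the right wedge write $x^0=\varrho\sinh\tau$ and $x^1=\varrho\cosh\tau$. Take a nonzero real $b\in C_c^\infty((0,\infty))$. Let $S(x)$ be multiplication by $b(\varrho)\cos(\tau+\theta)$ on $L^2(S^1,d\theta/2\pi)$, and set $S=0$ outside the wedge. Then $S$ depends smoothly on $x$ throughout Minkowski space.

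Consider $\Phi=\Phi_0\otimes1+1\otimes S$ on the cyclic subspace of $\Omega_0\otimes1$. It satisfies (W), (L) and (I), with boosts acting by rotation on $S^1$. Its correlation functions are sums of tensor products of free correlation functions with smooth functions, so $WF(w_n)\subset Z_n$.

For suitable real $f$ supported in the wedge, $S$ adds atoms of equal positive weight at $k=\pm1$ to the spectral measure of $\Phi_0(f)\Omega_0$. This violates (10), so the state is not KMS at the Hawking temperature. Any version of Theorem 1 for merely smooth states therefore needs further input, such as the linear field equation used in [KW] and in Section 6.

## References

* [BCFM] R. Bousso, H. Casini, Z. Fisher, J. Maldacena, Phys. Rev. D 91 (2015) 084030.
* [BEM] J. Bros, H. Epstein, U. Moschella, Commun. Math. Phys. 196 (1998) 535; gr-qc/9801099.
* [BGP] C. Bär, N. Ginoux, F. Pfäffle, *Wave Equations on Lorentzian Manifolds and Quantization*, EMS, 2007.
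* [BW] J. Bisognano, E. Wichmann, J. Math. Phys. 16 (1975) 985; 17 (1976) 303.
* [CS] A. P. Contini, A. Strohmaier, *Hadamard states for spacetimes with timelike boundaries*, arXiv:2609.13358.
* [G] C. Gérard, *The Hartle–Hawking–Israel state on stationary black hole spacetimes*, arXiv:1806.07645.
* [GLRV] D. Guido, R. Longo, J. Roberts, R. Verch, Rev. Math. Phys. 13 (2001) 125.
* [GW] C. Gérard, M. Wrochna, *Analytic Hadamard states, Calderón projectors and Wick rotation near analytic Cauchy surfaces*, arXiv:1706.08942.
* [H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, 2nd ed., Springer, 1990.
* [HNS] R. Haag, H. Narnhofer, U. Stein, Commun. Math. Phys. 94 (1984) 219.
* [Ho] S. Hollands, *A general PCT theorem for the operator product expansion in curved spacetime*, gr-qc/0212028.
* [Ja] T. Jacobson, Phys. Rev. D 50 (1994) R6031.
* [Jo] R. Jost, Helv. Phys. Acta 30 (1957) 409.
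* [K] B. S. Kay, J. Math. Phys. 34 (1993) 4519.
* [KL] B. S. Kay, U. Lupo, Class. Quantum Grav. 33 (2016) 215001; arXiv:1502.06582.
* [KW] B. S. Kay, R. M. Wald, Phys. Rep. 207 (1991) 49.
* [Lu] U. Lupo, *On the global "two-sided" characteristic Cauchy problem for linear wave equations on manifolds*, arXiv:1708.04953.
* [PSV] N. Pinamonti, K. Sanders, R. Verch, *Local incompatibility of the microlocal spectrum condition with the KMS property along spacelike directions in quantum field theory on curved spacetime*, arXiv:1806.02124.
* [R] M. Radzikowski, Commun. Math. Phys. 179 (1996) 529.
* [Sa] K. Sanders, Lett. Math. Phys. 105 (2015) 575; arXiv:1310.5537.
* [Se] G. L. Sewell, Ann. Phys. 141 (1982) 201.
* [So] J. Sorce, *Analyticity and the Unruh effect: a study of local modular flow*, arXiv:2403.18937.
* [SV] S. J. Summers, R. Verch, Lett. Math. Phys. 37 (1996) 145.
* [SVW] A. Strohmaier, R. Verch, M. Wollenberg, J. Math. Phys. 43 (2002) 5514; math-ph/0202003.
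* [SW1] A. Strohmaier, E. Witten, *Analytic states in quantum field theory on curved spacetimes*, arXiv:2302.02709.
* [SW2] A. Strohmaier, E. Witten, *The timelike tube theorem in curved spacetime*, arXiv:2303.16380.
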